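\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{fact}[lem]{Fact}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{que}[lem]{Question}
\newtheorem{defn}[lem]{Definition}
\newtheorem{claim}[lem]{Claim}
\newtheorem{main}{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\CP}{{\mathbb C}P^2}
\newcommand{\CPb}{\overline{{\mathbb C}P^2}}

\title{Infinite order corks after one stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every closed oriented 3-manifold $Y$ we give a finite index subgroup of its mapping class group whose elements extend smoothly over $W\#S^2\times S^2$, for every compact simply connected 4-manifold $W$ bounded by $Y$.
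Hence no cork has infinite order after one stabilization.
Moreover, the 4-manifolds obtained by regluing a fixed simply connected submanifold fall into finitely many diffeomorphism types after one stabilization.
The same holds for the twisted $S^2$-bundle over $S^2$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Twist and stabilization.}
All manifolds are smooth and compact.
Manifolds of dimension 3 and 4 are oriented, and their diffeomorphisms preserve orientation.

Let $W$ be a connected codimension 0 submanifold in the interior of a 4-manifold $X$.
For a diffeomorphism $f$ of $\partial W$ we write
$$X(W,f)=(X-\operatorname{int}W)\cup_f W$$
and call this manifold a {\it twist} of $X$.
The pair $(W,f)$ is a {\it cork} if $W$ is contractible and $f$ does not extend to a diffeomorphism of $W$.

We put $S_0=S^2\times S^2$ and $S_1=\CP\#\CPb$.
These are the two $S^2$-bundles over $S^2$, and the letter $S$ stands for either of them.
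A connected sum with $S$ is called a {\it stabilization}.
Exotic structures on simply connected 4-manifolds are related by both operations.
\begin{fact}[\cite{Wa}, \cite{CFHS}, \cite{Mat}]
\label{wall}
Let $X$ and $X'$ be closed simply connected 4-manifolds with isomorphic intersection forms.
Then $X\#^nS_0\cong X'\#^nS_0$ for some $n$, and $X'$ is a twist of $X$ along a contractible submanifold.
\end{fact}
Whether $n=1$ always suffices is an old problem.
One stabilization is known to suffice for particular constructions: for knot surgery \cite{Ak}, \cite{Au}, \cite{B}, and, under suitable hypotheses, for log transforms \cite{BS}.
For corks it does not suffice.
\begin{fact}[Kang \cite{K}]
\label{kang}
There is a cork $(C,f)$ such that $f$ does not extend over $C\#S_0$.
\end{fact}

\subsection{Infinite order corks.}
A cork $(C,f)$ has {\it infinite order} if no nonzero power of $f$ extends over $C$.
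\begin{fact}[Gompf \cite{G}]
\label{gompf}
There are a cork $(C,f)$ and an embedding of $C$ in a closed 4-manifold $X$ such that the twists $X(C,f^n)$, $n\in\Z$, are distinguished by their Seiberg-Witten invariants.
\end{fact}
There are also corks for the groups $\Z^n$ \cite{T} and for some infinite non-abelian groups \cite{Ma}, and there are Stein corks of infinite order \cite{Te}.
It is natural to try to combine Facts~\ref{kang} and \ref{gompf}.
\begin{que}
\label{Q}
Is there a cork $(C,f)$ such that no nonzero power of $f$ extends over $C\#S_0$?
Can the twists along a single cork give infinitely many 4-manifolds which stay distinct after one stabilization?
\end{que}

\subsection{The extension group.}
For a closed 3-manifold $Y$, let $\M(Y)$ be the group of isotopy classes of diffeomorphisms of $Y$.
\begin{defn}
Let $W$ be a connected 4-manifold with boundary $Y$.
The {\rm extension group} $\E(W)\subset\M(Y)$ consists of the classes which extend to diffeomorphisms of $W$.
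We say that $W$ has {\rm $\pi_1$-null boundary} if every loop in $Y$ is null-homotopic in $W$.
\end{defn}
A simply connected $W$ has $\pi_1$-null boundary.
If $(C,f)$ is an infinite order cork, then $\E(C)$ has infinite index.

\subsection{Results.}
The first result (Theorem~\ref{index}) says that after one stabilization the extension group always has finite index.
The second (Theorem~\ref{family}) is the resulting finiteness theorem for twists.
Together they answer both parts of Question~\ref{Q} negatively, with no assumption on the cork or on its gluing map.
The third (Theorem~\ref{twists}) describes explicit diffeomorphisms which extend.

These results do not decide whether one stabilization suffices for every exotic pair of closed simply connected 4-manifolds.

\subsection{Finite index.}
\begin{main}
\label{index}
For every closed 3-manifold $Y$ there is a normal subgroup $\Gamma(Y)\subset\M(Y)$ of finite index with the following property.
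If $W$ is any connected 4-manifold with $\pi_1$-null boundary $Y$, then
$$\Gamma(Y)\subset\E(W\#S_0)\cap\E(W\#S_1).$$
\end{main}
We write $c(Y)$ for the index of $\Gamma(Y)$.
The manifold $Y$ may be reducible or disconnected, and its homology is arbitrary.
\begin{cor}
Let $C$ be a contractible 4-manifold.
For every diffeomorphism $f$ of $\partial C$, the power $f^{c(\partial C)}$ extends over $C\#S$.
If a group acts on $\partial C$, then all elements of a subgroup of index at most $c(\partial C)$ extend over $C\#S$.
\end{cor}
\begin{main}
\label{family}
Let $W$ be a connected codimension 0 submanifold in the interior of a 4-manifold $X$, and let $Y=\partial W$.
\begin{enumerate}
\item If $W$ has $\pi_1$-null boundary, then the manifolds $X(W,f)\#S$, $f\in\M(Y)$, have at most $c(Y)$ diffeomorphism types.
\item In general, suppose that the loops in $Y$ lie in the normal closure of $k$ elements of $\pi_1(W)$.
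Then the manifolds $X(W,f)\#^{k+1}S$ with $X(W,f)$ simply connected have at most $2^kc(Y)$ diffeomorphism types.
\item If $X$ is closed, there is a number $n$ such that any two simply connected twists of $X$ along $W$ with isomorphic intersection forms become diffeomorphic after $n$ stabilizations by $S_0$.
\end{enumerate}
\end{main}
\begin{que}
Does finiteness in (2) still hold if $k+1$ is replaced by $1$?
\end{que}

\subsection{Torus twists.}
Let $\T(Y)\subset\M(Y)$ be the subgroup generated by the Dehn twists along embedded tori (Section~\ref{torus}).
Let $\T_2(Y)$ be the subgroup generated by the squares of these twists.
Both subgroups are normal.
\begin{main}
\label{twists}
Let $W$ be a simply connected 4-manifold with boundary $Y$.
If $W$ is not spin, or if $b_1(Y)=0$, then $\T(Y)\subset\E(W\#S_1)$.
\end{main}
For example, the groups acting on the corks of \cite{G} and \cite{T} are generated by torus twists.
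So all their elements extend after one stabilization by $S_1$.

The closest earlier work is that of Baykur and Sunukjian \cite{BS}, who use round handles to compare a manifold with its log transforms after one stabilization.
Section~\ref{ext} is a relative version of their argument, and its local statement is also contained in Montesinos's work on twins \cite{Mo}.
That argument extends a given torus twist over only one of the two stabilizations, and which one depends on the twist.
The square of a twist, however, extends over both.
The main new step is therefore three-dimensional: $\T_2(Y)$ has finite index for every irreducible $Y$ (Proposition~\ref{irreducible}).
This refines Johannson's theorem on $\T(Y)$ \cite{J}.

\section{Diffeomorphisms which extend.}
\label{ext}
In this section $W$ is a connected 4-manifold with boundary $Y$.

\subsection{Torus twists and log transforms.}
\label{torus}
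Let $T\subset Y$ be an embedded torus, possibly compressible, and let $\alpha$ be an essential simple closed curve on $T$.
Identify a neighborhood of $T$ with $(\R/\Z)^2\times[0,1]$ so that $\alpha$ is the first circle factor.
The {\it torus twist} $\tau=\tau_{T,\alpha}$ is given there by
$$\tau(x,y,u)=(x+\rho(u),y,u),$$
where $\rho$ equals $0$ near $0$ and $1$ near $1$.
It is the identity elsewhere.
For fixed $T$, the assignment $\alpha\mapsto\tau_{T,\alpha}$ extends to a homomorphism $H_1(T)\to\M(Y)$.

Push $\alpha$ into the interior of $W$ along a collar.
The coordinates $y$, $u$ and the collar coordinate frame its normal bundle.
Let $W^{\alpha,0}$ be the result of surgery on this framed circle.
A circle in an oriented 4-manifold has two framings, and we let $W^{\alpha,1}$ be the result of surgery with the other one.
Both manifolds have boundary $Y$.

Take a collar $Y\times[0,3]$ with $Y\times0=\partial W$.
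Put $D=[0,1]\times[1,2]$, where the first factor is the coordinate $u$, and put
$$U=W-\operatorname{int}(T\times D).$$
The new boundary component of $U$ is $F\times S^1$, where $F=\alpha\times\partial D$ and $S^1$ is the $y$-circle.
For a slope $r$ on $F$, let $V_r$ be the solid torus with boundary $F$ and meridian $r$, and put
$$U(r)=U\cup(V_r\times S^1).$$

Let $\mu=\partial D$ and $\mu_n=\mu+n\alpha$.
Cut $W$ along $Y\times1$ and reglue by $\tau^n$.
This changes the identification of $\partial W$ with $Y$ by $\tau^n$.
On the other hand, the regluing is supported in one face of $T\times D$.
It leaves $U$ unchanged and alters the gluing of $T\times D$ by the $n$-th power of the Dehn twist of $F$ along $\alpha$.
So, for a suitable orientation of $\mu$,
\begin{equation}
\label{marking}
U(\mu_n)\text{ is }W\text{ with its boundary identification changed by }\tau^n.
\end{equation}

\subsection{Surgery on the core circle.}
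Let $r$ and $s$ be slopes on $F$ which meet once.
Then $s$ is a longitude of $V_r$, so it frames the core of $V_r$.
Together with the $S^1$-direction it frames the circle $\text{core}(V_r)\times\{\text{pt}\}$ in $U(r)$.
Let $U(r;s)$ be the result of surgery on this framed circle.
\begin{lem}
\label{round}
There are diffeomorphisms
$$U(r;s)\cong U(r;s+2r)\quad\text{and}\quad U(r;s)\cong U(s;r)$$
which are the identity on $Y$.
\end{lem}
\begin{proof}
The first holds because $\pi_1SO(3)=\Z/2$.

For the second we argue as in \cite{BS}.
Attach a 2-handle to $V_r\times[0,1]$ along the core of $V_r\times1$ with framing $s$.
We get a cobordism $Z$ from $V_r$ to $V_s$ which is a product along $F$.
Seen from the other end, it is a 2-handle attached along the core of $V_s$ with framing $r$.

The 5-dimensional cobordism $Z\times S^1$ has a Morse-Bott function with one critical circle, of index 2.
Perturb the function near this circle by a height function on $S^1$.
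We obtain one critical point of index 2 and, above it, one of index 3.
The level set between them is the surgery of $V_r\times S^1$ on the core of $V_r$ with framing $s$.
Seen from above, it is the surgery of $V_s\times S^1$ on the core of $V_s$ with framing $r$.
Gluing in $U$ finishes the proof.
\end{proof}
\begin{prop}
\label{square}
We have $\tau\in\E(W^{\alpha,1})$ and $\tau^2\in\E(W^{\alpha,0})$.
If $W$ has $\pi_1$-null boundary, then
$$\T_2(Y)\subset\E(W\#S_0)\cap\E(W\#S_1).$$
\end{prop}
\begin{proof}
Under (\ref{marking}) the core of $V_{\mu_n}$ is the pushed-in copy of $\alpha$.
The slope $\alpha$ gives its product framing, and the slopes $\alpha\pm\mu_n$ give the other framing.
Hence $U(\mu_n;\alpha)$ is $W^{\alpha,0}$ and $U(\mu_n;\mu_{n\pm1})$ is $W^{\alpha,1}$, in both cases with the boundary identification changed by $\tau^n$.
By Lemma~\ref{round} we have
$$U(\mu_0;\mu_1)\cong U(\mu_1;\mu_0)$$
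and
$$U(\mu_0;\alpha)\cong U(\alpha;\mu_0)\cong U(\alpha;\mu_2)\cong U(\mu_2;\alpha)$$
relative to $Y$.
This proves the first assertion.

If $\alpha$ is null-homotopic in $W$, then $W^{\alpha,0}$ and $W^{\alpha,1}$ are $W\#S_0$ and $W\#S_1$ in some order, relative to the boundary \cite[Section 5.2]{GS}.
The square $\tau^2$ extends over both.
\end{proof}

\subsection{Proof of Theorem~\ref{twists}.}
Suppose that $W$ is not spin.
An isotopy of a circle across an immersed sphere on which $w_2$ is nonzero exchanges the two framings.
Hence $W\#S_0\cong W\#S_1$ relative to the boundary \cite[Section 5.2]{GS}, and Proposition~\ref{square} gives the result.

Suppose that $W$ is spin and $b_1(Y)=0$.
A torus $T\subset Y$ inherits a spin structure.
Let $q:H_1(T;\Z/2)\to\Z/2$ be its quadratic form \cite{Jo}.
For an essential simple closed curve $\alpha$ we have $q(\alpha)=0$ exactly when the induced spin structure on $\alpha$ bounds, that is, exactly when $W^{\alpha,0}$ is spin.

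Since $b_1(Y)=0$, the torus $T$ bounds a spin 3-manifold in $Y$.
So $q$ has Arf invariant zero, and $H_1(T;\Z)$ has a basis $\alpha,\beta$ with $q(\alpha)=q(\beta)=0$.
Then $W^{\alpha,1}$ and $W^{\beta,1}$ are both $W\#S_1$.
By Proposition~\ref{square}, $\tau_{T,\alpha}$ and $\tau_{T,\beta}$ lie in $\E(W\#S_1)$.
They generate all twists along $T$.
\qed

\subsection{Slides.}
\label{slides}
Let $\Sigma\subset Y$ be an embedded 2-sphere.
The {\it sphere twist} along $\Sigma$ rotates the spheres of a neighborhood $\Sigma\times[0,1]$ by the nontrivial loop in $SO(3)$.

Let $Y'$ be obtained by removing this neighborhood and capping off with two balls $B_+$ and $B_-$.
Take an isotopy $\phi_t$ of $Y'$ which starts at the identity, fixes $B_-$, and ends at a map $\phi_1$ fixing $B_+$ pointwise.
Extending $\phi_1$ by the identity on $\Sigma\times[0,1]$, we get a diffeomorphism of $Y$.
We call it a {\it slide} along $\Sigma$.

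Slides need no stabilization.
The reason is the standard fact that homotopic arcs in a 4-manifold are isotopic.
\begin{lem}
\label{slide}
Suppose that $W$ has $\pi_1$-null boundary, and let $\sigma$ be a slide along $\Sigma$.
Then $\sigma$, or its product with the sphere twist along $\Sigma$, lies in $\E(W)$.
\end{lem}
\begin{proof}
Attach a 3-handle to $W$ along $\Sigma$.
The result $W^+$ has boundary $Y'$, and $W$ is the exterior of the cocore $a$, an arc joining the centers of $B_+$ and $B_-$.
Using $\phi_t$ on a collar, extend $\phi_1$ to a diffeomorphism $\Phi$ of $W^+$.

Up to homotopy, $\Phi(a)$ differs from $a$ by the loop traced by the center of $B_+$.
This loop can be pushed into $Y$, so it is null-homotopic in $W^+$.
Therefore $\Phi(a)$ is isotopic to $a$ relative to its ends.
After an isotopy relative to $Y'$, the map $\Phi$ fixes $a$ and acts on a tubular neighborhood $a\times B^3$ by a loop in $SO(3)$.
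Its restriction to $W$ is the required extension.
\end{proof}

\section{Squares of Dehn twists.}
In Sections~\ref{loops} and \ref{surfaces}, $B$ is a compact connected surface, not necessarily orientable.
Non-orientable surfaces are needed because they occur as bases of Seifert pieces.

\subsection{Squares of simple loops.}
\label{loops}
Let $P(B)$ be the quotient of $\pi_1(B,*)$ by the normal closure of the squares of all two-sided simple loops based at $*$.
\begin{lem}
\label{Pfinite}
The group $P(B)$ is finite.
\end{lem}
\begin{proof}
Removing a disk only enlarges the group, so we assume $\partial B\neq\emptyset$.
Call a collection of simple based loops a {\it system} if they meet only at $*$.
If $x,y$ form a system, then some end of $x$ is adjacent at $*$ to some end of $y$.
Joining these two ends, we see the following.
\begin{itemize}
\item[$(*)$] One of the products $x^{\pm1}y^{\pm1}$ is represented by a simple based loop.
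\end{itemize}
In particular, if $x$ and $y$ are both two-sided, then $x$, $y$ and $xy$ all have trivial square in $P(B)$.
Thus $x$ and $y$ commute.
If $B$ is orientable, then $\pi_1(B)$ is generated by a system of two-sided loops, and the lemma follows.

Suppose that $B$ is non-orientable.
Such a surface is a disk with twisted bands, since an untwisted band can be slid over a twisted one.
So $\pi_1(B)$ is generated by a system $x_1,\dots,x_m$ of one-sided loops.
\begin{claim}
If $x$ is a one-sided simple loop, then $z=x^2$ satisfies $z^2=1$ and has at most two conjugates in $P(B)$.
\end{claim}
To prove the claim, write $B$ as the union of a M\"obius band neighborhood of $x$ and a connected surface $B'$, with $*$ on their common boundary circle.
This circle is two-sided and represents $z$, so $z^2=1$.
By $(*)$, $z$ commutes with every two-sided simple based loop in $B'$.
It also commutes with $x$.
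Since $x$ and $\pi_1(B')$ generate $\pi_1(B)$, the element $z$ is central if $B'$ is orientable.

Otherwise take a generating system $y_1,\dots,y_l$ of one-sided loops in $B'$.
Each $y_i^2$ is represented by a two-sided simple based loop in $B'$.
By $(*)$ so is one of the products $y_i^{\pm1}y_j^{\pm1}$, for each $i\neq j$.
Hence $z$ commutes with every word of even length in the $y_i$.
Put $y=y_1$ and $z'=yzy^{-1}=y^{-1}zy$.
Then conjugation by $\pi_1(B')$ preserves the set $\{z,z'\}$.

By $(*)$ we may assume $(xy)^2=1$, since inverting $x$ or $y$ changes neither $z$ nor $z'$.
Then
$$xz'x^{-1}=(xy)z(xy)^{-1}=(y^{-1}x^{-1})z(xy)=y^{-1}zy=z'.$$
So $x$ also preserves $\{z,z'\}$, and the claim is proved.

By Dicman's lemma \cite[14.5.7]{Ro}, a finite conjugation-invariant set of torsion elements generates a finite group.
Hence the normal closure of $x_1^2,\dots,x_m^2$ in $P(B)$ is finite.
In the quotient by this subgroup the $x_i$ have trivial squares, and they commute by $(*)$.
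Thus the quotient is finite as well.
\end{proof}

\subsection{Surfaces.}
\label{surfaces}
Let $\M(B)$ be the mapping class group of $B$ relative to the boundary.
If $B$ is closed and orientable, we take orientation preserving classes.
Let $\T_2(B)$ be the normal subgroup generated by the squares of the Dehn twists along all two-sided simple closed curves.

Write the closed non-orientable surface $N_g$ as a sphere with $g$ crosscaps.
Let $y_{ij}$ be the standard crosscap slide, which pushes the $i$-th crosscap through the $j$-th.
It is supported in a one-holed Klein bottle containing these two crosscaps and no other.
The {\it level 2 subgroup} is the kernel of the action on $H_1(B;\Z/2)$, so it has finite index.
\begin{fact}
\label{level2}
\begin{enumerate}
\item {\rm (Humphries \cite{H})} For a closed orientable surface of genus at least 2, the level 2 subgroup is generated by squares of Dehn twists.
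\item {\rm (Szepietowski \cite{S2}, see also \cite{HS})} For $g\ge4$, the level 2 subgroup of $\M(N_g)$ is generated by the $y_{ij}$ together with squares of Dehn twists.
\end{enumerate}
\end{fact}
\begin{prop}
\label{surface}
For every $B$, the group $Q(B)=\M(B)/\T_2(B)$ is finite.
\end{prop}
\begin{proof}
Define $Q(B,*)$ in the same way for a surface with a marked point.
Consider the Birman exact sequence (\cite{FM}, \cite{Ko})
$$\pi_1(B,*)\to\M(B,*)\to\M(B)\to1.$$
The push along a two-sided simple loop is a product of Dehn twists along two disjoint curves.
Its square is therefore trivial in $Q(B,*)$.
By Lemma~\ref{Pfinite},
\begin{equation}
\label{push}
\text{the image of }\pi_1(B,*)\text{ in }Q(B,*)\text{ is finite.}
\end{equation}
Every Dehn twist of $B$ lifts to one of $(B,*)$.
So if $Q(B)$ is finite, then $Q(B,*)$ is finite.
Replacing the marked point by a boundary circle passes to a subgroup of index at most 2 and then extends it centrally by the boundary twist.
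This preserves the finiteness of $Q$.
By induction on the number of boundary circles we may assume that $B$ is closed.

The sphere, $N_1$ and $N_2$ have finite mapping class groups.
For the torus and $N_3$ the groups are $SL_2(\Z)$ and $GL_2(\Z)$ (\cite{FM}, \cite{BC}).
The two elementary matrices are Dehn twists, and their squares generate a subgroup of finite index.
The other orientable surfaces are covered by Fact~\ref{level2}(1).

Let $B=N_g$ with $g\ge4$.
Blowing up a marked point to the $i$-th crosscap gives a homomorphism
$$b_i:\M(N_{g-1},*)\to\M(N_g)$$
which takes Dehn twists to Dehn twists \cite{S1}.
Let $P_i\subset Q(N_g)$ be the image of the point-pushing subgroup.
It is finite by (\ref{push}), and it contains $y_{ij}$ for all $j\ne i$.

Let $t$ be the Dehn twist along the two-sided non-separating curve in the one-holed Klein bottle supporting $y_{ij}$.
Then $y_{ij}ty_{ij}^{-1}=t^{-1}$.
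Moreover $t^{\pm1}$ takes the core of the $i$-th crosscap to that of the $j$-th, so it conjugates $y_{ij}$ to $y_{ji}^{\pm1}$ (see \cite{S1}).
Since $t^2=1$ in $Q(N_g)$, we obtain
$$y_{ji}=y_{ij}^{\pm1}\quad\text{in }Q(N_g).$$

It follows that every $y_{kl}$ normalizes every $P_i$.
Indeed, if $i\in\{k,l\}$, then $y_{kl}\in P_i$.
Otherwise $y_{kl}$ lies in the image of $b_i$, and the point-pushing subgroup is normal in $\M(N_{g-1},*)$.

Let $G\subset Q(N_g)$ be generated by the $y_{kl}$.
It is generated by its finite normal subgroups $G\cap P_1,\dots,G\cap P_g$, so it is finite.
By Fact~\ref{level2}(2) it has finite index in $Q(N_g)$.
\end{proof}

\subsection{Irreducible 3-manifolds.}
A torus in a Seifert manifold is {\it vertical} if it is a union of regular fibers.
\begin{fact}[{\cite[Sections 25, 27]{J}}, \cite{Mc3}, \cite{HoM}]
\label{johannson}
Let $Y$ be a closed connected irreducible 3-manifold other than $T^3$.
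There are a finite, possibly empty, set $\mathcal J$ of disjoint tori in $Y$ and Seifert fibrations of some of the complementary pieces with the following property.
The twists along the tori of $\mathcal J$ and along the vertical tori of these pieces generate a finite index subgroup of $\M(Y)$.
\end{fact}
Here $\mathcal J$ comes from the JSJ decomposition.
For Haken manifolds this is due to Johannson, building on work of Waldhausen.
For non-Haken $Y$ the group $\M(Y)$ is finite as a consequence of geometrization.
The only flat manifold other than $T^3$ with infinite $\M(Y)$ is taken with its fibration over $S^2(2,2,2,2)$.
\begin{prop}
\label{irreducible}
If $Y$ is closed, connected and irreducible, then $\T_2(Y)$ has finite index in $\M(Y)$.
\end{prop}
\begin{proof}
For $Y=T^3$ we have $\M(Y)=SL_3(\Z)$, and the elementary matrices are torus twists.
The normal closure of their squares is the level 2 congruence subgroup \cite{Me}.

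Now let $Y\neq T^3$ and put $Q=\M(Y)/\T_2(Y)$.
The twists along one torus of $\mathcal J$ generate a subgroup of $Q$ of order at most 4.
The subgroups belonging to different tori of $\mathcal J$ and to different Seifert pieces commute with one another, since their supports can be made disjoint.
By Fact~\ref{johannson} it remains to show that the vertical twists of one Seifert piece generate a finite subgroup of $Q$.

Remove from the piece fibered neighborhoods of the exceptional fibers and of one regular fiber.
We obtain a circle bundle with structure group $O(2)$ over a surface $B$ with $\partial B\neq\emptyset$.
Let $\mathcal G$ be the group of isotopy classes of bundle automorphisms which cover diffeomorphisms of $B$ and are the identity on the boundary.
Extension by the identity gives a homomorphism $\mathcal G\to Q$, whose image contains all vertical twists of the piece.
Let $K$ be its kernel.

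There is an exact sequence
$$H_1(B;\Z)\to\mathcal G\to\M(B).$$
Indeed, fiberwise rotations fixing the boundary are classified by $H^1(B,\partial B)$ with coefficients in the orientation system of the fibers.
Since $Y$ is oriented, this is the orientation system of $B$, and Poincar\'e duality gives $H_1(B;\Z)$.

The class of a two-sided simple closed curve maps to the twist, in the fiber direction, along the vertical torus over that curve.
Such classes generate a finite index subgroup of $H_1(B;\Z)$, because twice a one-sided curve is homologous to a two-sided one.
Their doubles map into $K$.
Hence $K$ meets the kernel of $\mathcal G\to\M(B)$ in a subgroup of finite index.

Every Dehn twist of $B$ lifts to a vertical torus twist.
So the image of $K$ in $\M(B)$ contains $\T_2(B)$, and it has finite index by Proposition~\ref{surface}.
Therefore $K$ has finite index in $\mathcal G$.
\end{proof}

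\subsection{Proof of Theorem~\ref{index}.}
First let $Y$ be connected.
By the prime decomposition, $Y$ is obtained from a 3-sphere with holes $Y_0$ by attaching punctured irreducible manifolds $Y_1^\circ,\dots,Y_m^\circ$ and some copies of $S^2\times[0,1]$.
Let $Y_i$ be the closed manifold corresponding to $Y_i^\circ$.
\begin{fact}
\label{reducible}
\begin{enumerate}
\item {\rm (\cite{Mc1})} The group $\M(Y)$ is generated by slides and by diffeomorphisms which preserve $Y_0$.
\item {\rm (\cite{Mc2})} The sphere twists generate a finite normal subgroup $\mathcal R$ of $\M(Y)$.
\item {\rm (\cite{HaM}, \cite{HoM})} The group $\M(Y)$ is finitely generated.
\end{enumerate}
\end{fact}
Let $\mathcal N\subset\M(Y)$ be generated by all slides, all sphere twists and $\T_2(Y)$.
This subgroup is normal.
\begin{claim}
The subgroup $\mathcal N$ has finite index.
\end{claim}
\begin{proof}
By Fact~\ref{reducible}(1), every element of $\M(Y)/\mathcal N$ is represented by a diffeomorphism preserving $Y_0$.
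Those which also preserve each boundary sphere of $Y_0$ give a subgroup $H\subset\M(Y)/\mathcal N$ of finite index.

By the theorems of Smale and Cerf, such a diffeomorphism can be isotoped to be the identity on $Y_0$.
On each copy of $S^2\times[0,1]$ it is then isotopic, relative to the boundary, to the identity or to the sphere twist.
So $H$ is a quotient of the product of the mapping class groups of the $Y_i^\circ$ relative to their boundaries.

Each of these groups maps onto $\M(Y_i)$.
By the definition in Section~\ref{slides}, the kernel consists of slides.
A torus in $Y_i$ can be moved into $Y_i^\circ$, so the generators of $\T_2(Y_i)$ lift to elements of $\T_2(Y)$.
Therefore $H$ is a quotient of
$$\prod_{i=1}^m\M(Y_i)/\T_2(Y_i),$$
which is finite by Proposition~\ref{irreducible}.
\end{proof}
If $Y$ is disconnected, the product of the mapping class groups of its components has finite index in $\M(Y)$.
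Hence the claim and Fact~\ref{reducible}(2), (3) hold in this case too.

Now let $W$ have $\pi_1$-null boundary $Y$, and put $\E=\E(W\#S)$.
Proposition~\ref{square} gives $\T_2(Y)\subset\E$.
Lemma~\ref{slide}, applied to $W\#S$, shows that every slide lies in the subgroup $\E\mathcal R$.
Thus $\mathcal N\subset\E\mathcal R$, and
$$[\M(Y):\E]\le|\mathcal R|\cdot[\M(Y):\mathcal N].$$
The right side is a number $d$ which depends only on $Y$.

A finitely generated group has only finitely many subgroups of index at most $d$.
Let $\Gamma(Y)$ be the intersection of all such subgroups of $\M(Y)$.
It is normal, it has finite index, and it lies in $\E(W\#S)$ for every $W$ as above and for both choices of $S$.
\qed

\subsection{Proof of Theorem~\ref{family}.}
(1) Perform the connected sum inside $W$.
If $g\in\E(W\#S)$, an extension of $g$ gives
$$X(W,fg)\#S\cong X(W,f)\#S.$$
By Theorem~\ref{index}, the diffeomorphism type of $X(W,f)\#S$ depends only on the coset $f\Gamma(Y)$.

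(2) Represent the $k$ elements by disjoint circles in the interior of $W$.
They have $2^k$ framings.
Surgery with any of them gives a manifold $W'$ with $\pi_1$-null boundary $Y$.

Suppose that $X(W,f)$ is simply connected.
Then the circles lie in disjoint balls in $X(W,f)$.
So for a suitable choice of framings, depending on $f$, we have
$$(X-\operatorname{int}W)\cup_fW'\cong X(W,f)\#^kS.$$
Apply (1) to each of the $2^k$ manifolds $W'$.

(3) By (2), after $k+1$ stabilizations by $S_0$ the simply connected twists form a finite list.
Apply Fact~\ref{wall} to each pair in this list with isomorphic intersection forms, and take the largest number of stabilizations that occurs.
\qed

\subsection{A remark on the hypotheses.}
Theorem~\ref{index} cannot be improved in any of the following three ways.

First, $\Gamma(Y)$ cannot be replaced by $\M(Y)$, even for contractible $W$.
This is Fact~\ref{kang}.

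Second, $S_1=\CP\#\CPb$ cannot be replaced by any number of copies of just one of its summands.
By the blow-up formula, the manifolds of Fact~\ref{gompf} stay distinct after connected sum with $\#^k\CPb$.
Hence $\E(C\#^k\CPb)$ has infinite index for every $k$.
Reversing the orientation of $C$ gives the same conclusion for $\CP$.

Third, the condition on fundamental groups cannot be omitted.
Every element of $\E(T^2\times D^2\#S)$ preserves the kernel of $H_1(T^3)\to H_1(T^2\times D^2)$.
So this group has infinite index in $SL_3(\Z)$.

\end{document}
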